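# Delocalization at every disorder for non-summable random hopping on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random operators on $\ell^2(\mathbb Z^d)$ with an iid potential and independent centered hopping amplitudes of size $|x-y|^{-\alpha}$. For $d/2<\alpha<d$ we prove that the spectrum is the whole real line and is purely absolutely continuous, in every dimension and at every disorder strength. At the critical exponent $\alpha=d$ we prove that there are no eigenvalues, again at every disorder strength. This establishes the Anderson–Levitov delocalization criterion for random hopping and proves a conjecture of Jiang and Shi.

## 1. Introduction

About $R^d$ sites lie at distance of order $R$ from the origin. If the hopping decays like $R^{-\alpha}$, each of them resonates with the origin with probability of order $R^{-\alpha}$. On this basis Anderson [4] and Levitov [10] predicted that localization fails for $\alpha\le d$, however strong the disorder. For independent random hopping in $d=1$, Mirlin, Fyodorov, Dittes, Quezada and Seligman [11] predicted extended states for $\alpha<1$, critical states for $\alpha=1$, and localized states for $\alpha>1$.

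### 1.1 Results

Let $d\ge1$, let $|x|$ be the maximum norm, and put $B_L=\{x\in\mathbb Z^d:|x|\le L\}$. Consider the real symmetric matrix
$$H_{xx}=V_x,\qquad H_{xy}=J(x-y)+t(x-y)\,\xi_{xy}\quad(x\ne y).$$
We assume throughout:

* **(H1)** The $V_x$ are iid with a bounded density $\rho$, and $\rho\ge\rho_->0$ on some interval $[v_0-4\tau,v_0+4\tau]$ with $\tau>0$.
* **(H2)** The $\xi_{xy}=\xi_{yx}$ are iid over unordered pairs and independent of $V$. They have mean zero, variance one, and finite moments of all orders.
* **(H3)** The deterministic functions $J$ and $t$ are even, $J$ is finitely supported, and $0\le t(x)\le C|x|^{-\alpha}$ for some $\alpha>d/2$.

The condition $\alpha>d/2$ makes the rows of $H$ square summable, and $H$ is then almost surely essentially self-adjoint (Lemma 2.1). Let $\mu_x$ be the spectral measure of $\delta_x$.

**Theorem 1.** *Suppose that $d/2<\alpha<d$ and $t(x)\ge c|x|^{-\alpha}$ for some $c>0$. Then, almost surely, $\sigma(H)=\mathbb R$, the spectrum is purely absolutely continuous, and every $\mu_x$ has an almost everywhere positive density.*

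**Theorem 2.** *Suppose that $t(x)\ge f(|x|)$, where $f\ge0$ is nonincreasing and $\sum_{x\neq0}f(|x|)=\infty$. Then, almost surely, $\sigma(H)=\mathbb R$ and $H$ has no eigenvalues. In particular, this holds for $t(x)=\lambda|x|^{-d}$ and every $\lambda>0$.*

Neither theorem has a small or large parameter. They cover real Gaussian power-law band operators of any fixed bandwidth. They also cover the nearest-neighbor Anderson model with uniform potential of any strength, perturbed by an arbitrarily weak tail $\pm\lambda|x-y|^{-\alpha}$ with random signs.

Jiang and Shi [9, §1.1] consider $V+\lambda T$ with deterministic $|T_{xy}|\le C(1+|x-y|)^{-\alpha}$. They conjecture that at $\alpha=d$ there is such a model, with a bounded single-site density, for which pure point spectrum fails almost surely for arbitrarily small $\lambda$. Theorem 2 with random signs, followed by Fubini's theorem, proves this.

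**Corollary 3.** *Let $V$ satisfy (H1). There is a deterministic symmetric matrix $T$, with zero diagonal and $T_{xy}=\pm|x-y|^{-d}$, such that for every rational $\lambda>0$ the operator $V+\lambda T$ is almost surely essentially self-adjoint and has no eigenvalues.*

The threshold $\alpha=d$ is sharp. For $\alpha>d$ one has $\sum_{y\ne0}\mathbb E|H_{0y}|^\theta<\infty$ for some $\theta<1$, and the fractional moment method [1] gives pure point spectrum at strong disorder. We do not determine whether the continuous spectrum at $\alpha=d$ is singular, and we do not treat translation-invariant deterministic hopping.

### 1.2 Previous results

On the localized side, see Aizenman and Molchanov [1] and Jiang and Shi [9]. On the delocalized side, the strongest results I know are the following.

* Fan, Yang and Yin [8] prove delocalization of bulk eigenvectors for $N\times N$ complex Gaussian power-law band matrices in $d=1$. For $1/2\le\alpha\le1$, in our normalization, they need bandwidth at least $N^\varepsilon$. This gives no information on the infinite system at fixed bandwidth.
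* Von Soosten and Warzel [16] treat a Gaussian hierarchical analogue in infinite volume, in the range corresponding to $1/2<\alpha<3/4$. They prove Hölder continuity of the spectral measures on intervals where the density of states is assumed bounded below. They do not obtain absolute continuity, and they leave the range $3/4<\alpha<1$ open.
* For short-range models, absolutely continuous spectrum is known at sufficiently weak disorder on trees (see [2]), on a hyperbolic lattice [5], and, by the preprint [13], on an energy interval for $\mathbb Z^d$ with $d\ge3$. These models all localize at strong disorder.

### 1.3 Method

Our proof shares some features with the strategy by which Becker and Oltman [5] freed resonant delocalization [2, 3] from the tree recursion. Local resampling produces resonances, their number is compared with the decay of the coupling, and a Poincaré inequality controls the *relative* fluctuations of $\operatorname{Im}G_{00}$.

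Their argument needs nonamenability. It also loses a power of the distance when counting resonances, which is unaffordable on $\mathbb Z^d$. Our proof has two main steps.

First, we control correlations between resonances by a rank inequality (Proposition 3.3). This is a lower-tail version of an argument used for upper bounds in [7, 16], and it works almost down to the level spacing. It already yields Theorem 2.

Second, we apply a Poincaré inequality to the long bonds. We show that, if a large box carries a weak imaginary potential, then adding a stronger one on a smaller box hardly changes $\log\operatorname{Im}G_{00}$ (Proposition 6.1). Iterating inwards from infinity, we insert a fixed imaginary potential at the origin at bounded cost. The idea that random hopping increases the effective imaginary part from scale to scale comes from [16].

From now on the energy $E\in\mathbb R$ is fixed unless stated otherwise. Constants $c,C>0$ may depend on $E$ and on the model.

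## 2. Preliminaries

We write $P_F$ for the projection onto $\ell^2(F)$, $A_F=P_FAP_F$, and $\operatorname{Im}A=(A-A^*)/2i$. The Hilbert–Schmidt norm is $\|\cdot\|_{\rm HS}$.

**Lemma 2.1.** *Almost surely, $H$ is essentially self-adjoint on the finitely supported vectors.*

*Proof.* Let $\Pi$ project onto the orthogonal complement of all the vectors $(H+i)\delta_x$. It is measurable and translation covariant. Vectors $f$ in its range satisfy $\sum_yH_{xy}f(y)=if(x)$ for all $x$. Hence, for finite $\Lambda$,
$$P_\Lambda\Pi=-(H_\Lambda-i)^{-1}P_\Lambda HP_{\Lambda^c}\Pi .$$
Therefore
$$|\Lambda|\,\mathbb E\Pi_{00}=\mathbb E\|P_\Lambda\Pi\|_{\rm HS}^2\le\sum_{x\in\Lambda,\,y\notin\Lambda}\mathbb EH_{xy}^2 .$$
For $\Lambda=B_L$ the right side is $o(|\Lambda|)$, so $\Pi=0$. Since $H$ is real, both deficiency indices vanish. ∎

Deleting the off-diagonal entries of finitely many rows and columns is a bounded perturbation. Thus the restriction $H^{(F)}$ of $H$ to the complement of a finite set $F$ is also essentially self-adjoint.

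An *absorption* is a bounded deterministic function $\Gamma$ on $\mathbb Z^d$ with $\inf\Gamma>0$. Put
$$G=(H-E-i\Gamma)^{-1},\qquad W_x=\operatorname{Im}G_{xx}.$$
Then $G^{\mathsf T}=G$ and $\operatorname{Im}G=G^*\Gamma G$. In particular $W_x>0$. For a function $0\le w\le\Gamma$, it follows that
$$Q=w^{1/2}Gw^{1/2}\quad\text{satisfies}\quad Q^*Q\le\operatorname{Im}Q,\qquad\|Q\|\le1. \tag{2.1}$$
Likewise, if $\Gamma\ge\eta$ on $F$, then
$$\|G_F\|\le\eta^{-1},\qquad \eta\|P_FGh\|^2\le\operatorname{Im}\langle h,Gh\rangle\quad(h\in\ell^2). \tag{2.2}$$

For finite $F$, let $G^{(F)}=(H^{(F)}-E-i\Gamma)^{-1}$. The Schur formula reads
$$G_F=\big(H_F-E-i\Gamma_F-P_FHP_{F^c}\,G^{(F)}\,P_{F^c}HP_F\big)^{-1}. \tag{2.3}$$
In particular $G_{xx}=(V_x-\Sigma_x)^{-1}$, where $\operatorname{Im}\Sigma_x>0$ and $\Sigma_x$ does not depend on $V_x$. Writing $\mathbb E_x$ for integration over $V_x$, we obtain the usual spectral averaging bounds
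$$\mathbb E_xW_x\le\pi\|\rho\|_\infty,\qquad \mathbb E_x|G_{xx}|^\theta\le C_\theta,\qquad \mathbb E_x\mu_x(\mathcal N)\le\|\rho\|_\infty|\mathcal N|. \tag{2.4}$$
Here $0<\theta<1$, and the Borel set $\mathcal N$ does not depend on $V_x$. All these facts also hold for $H^{(F)}$.

Fix $\theta\in(d/2\alpha,1)$.

**Lemma 2.2.** *Let $L\geq1$, $F\subset B_L$, and $G'=G^{(F)}$, with any absorption. Condition on all entries of $H^{(F)}$ except the potentials outside $B_L$. Let $h$ be a real random vector, independent of these potentials and vanishing on $B_L$. Suppose its coordinates are independent and centered, with $\mathbb Eh_y^2\le C_1|y|^{-2\alpha}$. Then*
$$\mathbb P(|h^{\mathsf T}G'h|>\lambda)\le CL^{-c}(\lambda^{-\theta}+\lambda^{-2/3})\qquad(\lambda>0),$$
*where the constants depend only on $C_1,d,\alpha,\theta$ and $\|\rho\|_\infty$.*

*Proof.* Put $s(y)=\mathbb Eh_y^2$. Both $\sigma=\sum s(y)$ and $\sum s(y)^\theta$ are at most $CL^{-c}$. By (2.4), the diagonal part satisfies
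$$\mathbb E\Big|\sum_yh_y^2G'_{yy}\Big|^\theta\le C\sum_ys(y)^\theta ,$$
so Markov's inequality handles it.

Given $G'$, the off-diagonal part has second moment at most $2\|Q\|_{\rm HS}^2$, where $Q=s^{1/2}G's^{1/2}$. For $u>0$, define $Q_u$ in the same way with absorption $\Gamma+s/u$. By (2.1) and (2.4),
$$\mathbb E\|Q_u\|_{\rm HS}^2\le u\,\mathbb E\operatorname{Tr}\operatorname{Im}Q_u\le Cu\sigma .$$
The resolvent identity gives $Q_u=Q(1+iQ_u/u)$. So $\|Q_u\|_{\rm HS}\le u/2$ implies $\|Q\|_{\rm HS}\le u$, and $\mathbb P(\|Q\|_{\rm HS}>u)\le C\sigma/u$. The off-diagonal part therefore exceeds $\lambda/2$ with probability at most $C\sigma/u+Cu^2/\lambda^2$. Take $u=\sigma^{1/3}\lambda^{2/3}$. ∎

## 3. Counting resonances

In this section we assume $\sum_xt(x)=\infty$, which holds in both theorems. Let $T$ be the off-diagonal part of $H$.

**Lemma 3.1.** *For all $E'\in\mathbb R$ and $\varepsilon>0$ there is $M$ such that $\psi=|B_M|^{-1/2}\mathbf 1_{B_M}$ satisfies $\mathbb P(\|(T-E')\psi\|\le4\varepsilon)>0$.*

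*Proof.* The support of the law of $\xi$ contains numbers $a_+>0>a_-$. List the pairs $\{z,-z\}$, $z\neq0$, by nondecreasing norm. Choose $a(z)=a(-z)\in\{a_+,a_-\}$ successively, taking $a_+$ exactly when the preceding partial sum of $\sum t(z)a(z)$ is below $E'-\sum_{z\ne0} J(z)$. Since $t(z)\to0$ and $\sum t(z)=\infty$, the partial sums converge to this target.

We can thus fix $\ell$, larger than the range of $J$, such that
$$\Big|\sum_{0<|z|\le\ell}\big(J(z)+t(z)a(z)\big)-E'\Big|\le\varepsilon,\qquad\sum_{|z|>\ell}t(z)^2\le\varepsilon^2 .$$
Split $T=T_\le+T_>$ according to whether $|x-y|\le\ell$.

For any $\varepsilon'>0$, the event that $|\xi_{xy}-a(x-y)|\le\varepsilon'$ for all $x\in B_M$ and $0<|x-y|\le\ell$ has positive probability. Fix $\varepsilon'$ small, independently of $M$. On this event, $|B_M|^{1/2}(T_\le-E')\psi$ is bounded by $2\varepsilon$ on $B_{M-\ell}$. It is bounded uniformly in $M$ on $B_{M+\ell}$, and it vanishes elsewhere. Hence $\|(T_\le-E')\psi\|\le3\varepsilon$ for large $M$.

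Finally, $T_>$ is independent of this event and $\mathbb E\|T_>\psi\|^2\le\varepsilon^2$. ∎

Take $E'=E-v_0$ and require also that $V$ be close to $v_0$ on $B_M$. By ergodicity and Weyl's criterion, $E\in\sigma(H)$ almost surely. Applying this to all rational $E$ gives $\sigma(H)=\mathbb R$ almost surely.

For later use we allow a *modification* of $H$, in which finitely many $\xi_{xy}$ are replaced by independent standard Gaussians. A cube $F=x+B_L$ is *intact* if no replaced pair has both ends in $F$. Let $\mathbb E_F$ denote integration over all entries $H_{yz}$ with $y,z\in F$.

The next lemma is a quantitative long-range version of the block-shift argument of [18] and [5, §2].

**Lemma 3.2.** *Put $\gamma_0=\tau/12$. There are $L_0,c,C$ such that, for every modification, every intact cube $F$ of radius $L\ge L_0$, and every absorption $\Gamma\le\gamma_0$,*
$$\mathbb P\Big(\mathbb E_F\sum_{y\in F}W_y<e^{-CL^d}\Big)\le CL^{-c}.$$

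*Proof.* By translation, take $F=B_L$. Lemma 3.1 gives a box $U=B_M$, a real unit vector $\psi$ supported in $U$, and constants $C_0,c_0>0$ with the following property. For $L\ge M$, the event
$$\mathcal C=\big\{\|P_F(T+v_0-E)\psi\|\le\gamma_0,\ \ \|P_FTP_U\|\le C_0\big\}$$
has probability at least $c_0$. It involves only the hopping inside $F$, so the modification does not affect it.

Define a law $\mathbb P^*$ by conditioning on $\mathcal C$ and making the $V_y$, $y\in F$, iid uniform on $[v_0-\gamma_0,v_0+\gamma_0]$. All other entries keep their law. Put
$$\varphi(\zeta)=\psi^{\mathsf T}(H-E-i\Gamma-\zeta P_F)^{-1}\psi,\qquad\operatorname{Im}\zeta\ge0 .$$

*Step 1: shifting the potential.* For real $|\zeta|\le2\tau$, the law of $H_F$ under $\mathbb P$ dominates $c_0(2\gamma_0\rho_-)^{|F|}$ times the law of $H_F-\zeta$ under $\mathbb P^*$. Also $\sum_{y\in F}W_y\ge\operatorname{Im}\psi^{\mathsf T}G\psi$. Hence
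$$\mathbb E_F\sum_{y\in F}W_y\ge\frac{c_0(2\gamma_0\rho_-)^{|F|}}{4\tau}\ \mathbb E_F^*\int_{-2\tau}^{2\tau}\operatorname{Im}\varphi(\zeta)\,d\zeta. \tag{3.1}$$

By (2.3), $\varphi$ is rational. It is analytic with positive imaginary part on the closed upper half-plane, and $\varphi(\zeta)\sim-1/\zeta$ at infinity. So $\nu(d\zeta)=\pi^{-1}\operatorname{Im}\varphi(\zeta)\,d\zeta$ is a probability measure on $\mathbb R$, and
$$\tau\operatorname{Im}\varphi(i\tau)=\int\frac{\tau^2}{\zeta^2+\tau^2}\,\nu(d\zeta)\le\nu([-2\tau,2\tau])+\frac15 .$$
Thus the integral in (3.1) is at least $3\pi/10$ whenever $\tau\operatorname{Im}\varphi(i\tau)\ge1/2$.

*Step 2: removing the far couplings.* Let $H^\flat$ be $H$ with the entries between $U$ and $F^c$ deleted. Let $G^\flat$ be its resolvent with absorption $\Gamma+\tau\mathbf 1_F$, and put $\varphi^\flat=\psi^{\mathsf T}G^\flat\psi$. Under $\mathbb P^*$,
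$$(H^\flat-E-i\Gamma-i\tau P_F)\psi=-i\tau\psi+e,$$
where $e$ is supported in $F$ and $\|e\|\le3\gamma_0=\tau/4$. So $1=-i\tau\varphi^\flat+\psi^{\mathsf T}G^\flat e$, and (2.2) gives $\tau\operatorname{Im}\varphi^\flat\ge3/4$.

*Step 3: restoring them.* Let $G'$ be the resolvent of $H^{(U)}$ with absorption $\Gamma+\tau\mathbf 1_F$. Put
$$k=P_{F\setminus U}HP_U,\qquad h=P_{F^c}HP_U,\qquad\omega=\|h^{\mathsf T}G'h\| .$$
By (2.2), $\|k^{\mathsf T}G'h\|\le C_0\sqrt{\omega/\tau}$. Apply (2.3) on $U$ to both $H$ and $H^\flat$. Both inverses have norm at most $1/\tau$, so
$$|\varphi(i\tau)-\varphi^\flat|\le\tau^{-2}\big(\omega+2C_0\sqrt{\omega/\tau}\big).$$
Hence there is a constant $\omega_0>0$ such that $\omega\le\omega_0$ implies $\tau\operatorname{Im}\varphi(i\tau)\ge1/2$.

For large $L$ the entries of $h$ are centered, independent of one another, and independent of $G'$. Apply Lemma 2.2 to the columns of $h$ and to their pairwise sums. By polarization, $\mathbb P^*(\omega>\omega_0)\le CL^{-c}$.

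By Markov's inequality, $\mathbb E_F^*\mathbf 1_{\{\omega>\omega_0\}}\le1/2$ outside an event of probability $2CL^{-c}$. That event depends only on entries having the same law under $\mathbb P$ and $\mathbb P^*$. The lemma now follows from (3.1). ∎

**Proposition 3.3 (resonance count).** *Consider any modification. Let $F_1,\dots,F_n$ be disjoint intact cubes of radius $L\ge L_0$, and let $w=\sum_kw_k\mathbf 1_{F_k}$ with $w_k>0$. Suppose $w\le\Gamma\le\gamma_0$, and put $S=\sum_yw(y)W_y$. Then, for all real $j\ge1$,*
$$\mathbb P(S\le j)\le CL^{-c}+\frac{e^{CL^d}\,j}{\sum_kw_k}.$$

*Proof.* We have $S=\operatorname{Tr}\operatorname{Im}Q$, where $Q=w^{1/2}Gw^{1/2}$, and $0\le\operatorname{Im}Q\le1$ by (2.1). Changing the entries inside one cube changes $G$ by an operator of rank at most $|B_L|$. It therefore changes $\operatorname{Im}Q$ by a matrix of rank at most $2|B_L|$ and norm at most one. So it changes $S$ by at most $2|B_L|$.

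Put $S_k=w_k\sum_{y\in F_k}W_y$ and $j'=j+2|B_L|$. Let $H'$ be obtained by resampling the entries inside $F_k$. Then
$$\mathbb E\big[S_k\mathbf 1_{\{S\le j'\}}\big]
=\mathbb E\big[S_k(H')\mathbf 1_{\{S(H')\le j'\}}\big]
\ge\mathbb E\big[S_k(H')\mathbf 1_{\{S(H)\le j\}}\big]
=\mathbb E\big[(\mathbb E_{F_k}S_k)\mathbf 1_{\{S\le j\}}\big].$$
Summing over $k$ gives
$$j'\ge\mathbb E\Big[\mathbf 1_{\{S\le j\}}\sum_k\mathbb E_{F_k}S_k\Big]. \tag{3.2}$$

Call a cube bad if the event in Lemma 3.2 occurs. By Markov's inequality, outside an event of probability $2CL^{-c}$ the bad cubes carry at most half of the weight $\sum w_k$. In that case $\sum_k\mathbb E_{F_k}S_k\ge\frac12e^{-CL^d}\sum w_k$. Insert this in (3.2) and enlarge $C$. ∎

## 4. Proof of Theorem 2

We have already shown that $\sigma(H)=\mathbb R$. Let $H^{(0)}$ be $H$ with the origin removed, and put $G_\eta=(H^{(0)}-E-i\eta)^{-1}$. By the spectral theorem, $\|G_\eta g\|$ increases as $\eta\downarrow0$. Denote its limit by $\|g\|_*\in[0,\infty]$.

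**Step 1.** *For every $r$, almost surely,*
$$D_r:=\sum_{|x|>r}t(x)^2\|\delta_x\|_*^2=\infty .$$

Tile $\mathbb Z^d$ by cubes of radius $L\geq L_0$. Give each cube $F_k$ disjoint from $B_r$ the weight
$$w_k=\min\Big\{\gamma_0/2,\ \min_{x\in F_k}f(|x|)\Big\}>0 .$$
Since $f$ is monotone and $\sum_xf(|x|+2L)=\infty$, these weights have infinite sum. Keep finitely many of the cubes, define $w$ as in Proposition 3.3, and take $\Gamma=\eta+w$ with $0<\eta\le\min_kw_k$.

Let $G'=(H^{(0)}-E-i\Gamma)^{-1}$ and $S'=\sum_yw(y)\operatorname{Im}G'_{yy}$. For $x,y\ne0$ we have $G_{xy}-G'_{xy}=G_{x0}G_{0y}/G_{00}$, which has rank one. The rank argument above gives $|S-S'|\le2$.

Put $Q=w^{1/2}G_\eta w^{1/2}$. The resolvent identity gives $G'w^{1/2}=G_\eta w^{1/2}(1-iQ)^{-1}$, and $\|(1-iQ)^{-1}\|\le1$ because $\operatorname{Im}Q\ge0$. Hence
$$\begin{aligned}
S'&=\eta\|G'w^{1/2}\|_{\rm HS}^2+\|w^{1/2}G'w^{1/2}\|_{\rm HS}^2\\
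&\le\eta\|G_\eta w^{1/2}\|_{\rm HS}^2+\|Q\|_{\rm HS}^2
\le2\sum_xw(x)^2\|G_\eta\delta_x\|^2\le2D_r .
\end{aligned}$$
Here we used $\eta w\le w^2$ and $2w(x)w(y)\le w(x)^2+w(y)^2$.

Thus $\mathbb P(D_r\le j)\le\mathbb P(S\le2j+2)$. Apply Proposition 3.3, let the family of cubes increase, and then let $L\to\infty$. This gives $\mathbb P(D_r\le j)=0$ for every $j$.

**Step 2.** *The vector $h=(H_{x0})_{x\ne0}$ satisfies $\|h\|_*=\infty$ almost surely.*

This vector is independent of $H^{(0)}$. Condition on a realization of $H^{(0)}$ for which all $D_r$ are infinite. Suppose that $\{\|h\|_*\le M\}$ has positive probability for some $M$.

By Lévy's zero–one law, for every $\varepsilon>0$ there are $r$ and values of $(h_x)_{|x|\le r}$ given which this event has probability greater than $1-\varepsilon$. Two conditionally independent copies of $h$ differ by
$$g=\sum_{|x|>r}t(x)(\xi_{x0}-\xi'_{x0})\delta_x ,$$
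so $\mathbb P(\|g\|_*\le2M)>1-2\varepsilon$.

Put $\sigma_\eta^2=\sum_{|x|>r}t(x)^2\|G_\eta\delta_x\|^2$. Independence gives $\mathbb E\|G_\eta g\|^2=2\sigma_\eta^2$ and $\mathbb E\|G_\eta g\|^4\le C\sigma_\eta^4$. By the Paley–Zygmund inequality, $\mathbb P(\|G_\eta g\|\ge\sigma_\eta)\ge c_1$, where $c_1>0$ depends only on the law of $\xi$. Choosing $2\varepsilon<c_1$ gives $\sigma_\eta\le2M$ for all $\eta$. Then $D_r\le4M^2$, a contradiction.

**Step 3.** We finish as in Simon and Wolff [15]. By Fubini's theorem, the set $\mathcal N$ of energies at which $\|h\|_*<\infty$ is almost surely Lebesgue null. It does not depend on $V_0$, so $\mu_0(\mathcal N)=0$ almost surely by (2.4).

Suppose $H\phi=E\phi$ with $\phi\in\ell^2$ and $\phi(0)=1$. Let $\phi'$ be the restriction of $\phi$ to $x\neq0$. Then $h=-(H^{(0)}-E)\phi'$, so $\|h\|_*\le\|\phi'\|$ and $E\in\mathcal N$. Hence $\mu_0$ has no atoms. By translation invariance the same is true of every $\mu_x$, so $H$ has no eigenvalues. ∎

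## 5. A Gaussian estimate

We use two standard facts [12, §1.3; 14]. Let $(g_e)$ be finitely many independent standard Gaussians, and let $\Phi$ and $U_e$ be smooth bounded complex functions of them with bounded derivatives. The Poincaré inequality is
$$\operatorname{Var}\Phi\le\sum_e\mathbb E|\partial_e\Phi|^2 .$$
The divergence $\sum_e(g_eU_e-\partial_eU_e)$ has mean zero, and
$$\mathbb E\Big|\sum_e(g_eU_e-\partial_eU_e)\Big|^2=\sum_e\mathbb E|U_e|^2+\sum_{e,e'}\mathbb E\big[\partial_{e'}U_e\,\overline{\partial_eU_{e'}}\big]. \tag{5.1}$$

In this section $\Lambda=\Lambda_1\sqcup\Lambda_2$ is a finite set with both parts nonempty, and $0\in B\subset\Lambda$. Let $K$ be a deterministic complex symmetric matrix on $\Lambda$ with $\operatorname{Im}K\le-\eta<0$. Let $X$ be real symmetric, with $X_{ab}=\sqrt s\,g_{ab}$ for $a\in\Lambda_1$ and $b\in\Lambda_2$, and zero on the two diagonal blocks. For $\gamma\ge\eta$ put
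$$G=(K+X)^{-1},\qquad\widetilde G=(K+X-i\gamma P_B)^{-1}.$$
Let $W_y$ and $\widetilde W_y$ be the imaginary parts of their diagonal entries. Define
$$m_F=\mathbb E\sum_{y\in F}W_y,\qquad m_-=\min(m_{\Lambda_1},m_{\Lambda_2}),\qquad q=s/\eta^2 .$$

**Lemma 5.1.** *There is an absolute constant $C$ such that, for $0<\varepsilon\le1$,*
$$\mathbb P\big(|\widetilde W_0-W_0|>\varepsilon W_0\big)\le\frac{C\gamma}{\varepsilon\eta}\cdot\frac{\eta/s+m_B+q\,m_\Lambda}{m_-}.$$

*Proof.* We may assume $qm_\Lambda/m_-\le1/4$, since otherwise the claim is trivial. We repeatedly use $\|G\|\le1/\eta$ and $\|G\delta_y\|^2\le W_y/\eta$. Put
$$\varrho_-=sm_-/\eta,\qquad\varrho_+=sm_\Lambda/\eta,\qquad\text{so that}\qquad\frac{1+\varrho_+}{1+\varrho_-}\le\frac{m_\Lambda}{m_-}.$$

*Step 1: an exact expansion.* Let $P_1,P_2$ be the projections onto the two blocks. Define
$$D=s(\operatorname{Tr}P_2G)P_1+s(\operatorname{Tr}P_1G)P_2,\qquad G^{\rm o}=P_1GP_2+P_2GP_1,$$
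$$Z=(X+D+sG^{\rm o})G,\qquad Y=D-\mathbb ED+sG^{\rm o},\qquad A=(K-\mathbb ED)^{-1}.$$
The identity $(K+X)G=1$ becomes $G=A-AZ+AYG$. The matrix $A$ is deterministic and symmetric. With $v=A\delta_0$, we get
$$G_{0y}=v_y-v^{\mathsf T}Z\delta_y+v^{\mathsf T}YG\delta_y. \tag{5.2}$$
Since $\operatorname{Im}\mathbb ED\ge sm_-$,
$$\|v\|^2\le\frac{\operatorname{Im}A_{00}}{\eta(1+\varrho_-)}. \tag{5.3}$$

*Step 2: the term $Y$.* We have $\partial_{ab}\operatorname{Tr}P_kG=-2\sqrt s\,(GP_kG)_{ab}$ for $k=1,2$. The Poincaré inequality gives
$$\operatorname{Var}(\operatorname{Tr}P_kG)\le2s\,\mathbb E\|GP_kG\|_{\rm HS}^2\le2s\eta^{-3}m_{\Lambda_k}.$$
Since $\|G^{\rm o}\|\le1/\eta$, it follows that
$$\mathbb E\|Y\|^2\le4s^3\eta^{-3}m_\Lambda+2s^2\eta^{-2}\le4\eta^2q^2(1+\varrho_+). \tag{5.4}$$

*Step 3: the term $Z$.* Fix $y$ and write $u=G\delta_y$. Then
$$\partial_{a'b'}u_b=-\sqrt s\,(G_{ba'}u_{b'}+G_{bb'}u_{a'}).$$
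It follows that $v^{\mathsf T}Z\delta_y$ is the divergence of $U_{ab}=\sqrt s\,(v_au_b+v_bu_a)$. In particular it has mean zero. The first term in (5.1) is at most $2s\|v\|^2\,\mathbb EW_y/\eta$. The second is the expectation of
$$s^2\sum v_a\,(G_{ba'}u_{b'}+G_{bb'}u_{a'})\ \overline{v_{a'}\,(G_{b'a}u_b+G_{b'b}u_a)},$$
where $(a,b)$ and $(a',b')$ both range over $(\Lambda_1\times\Lambda_2)\cup(\Lambda_2\times\Lambda_1)$.

Split the range into its four product sets and expand the brackets. This gives sixteen terms. Up to projections $P_1,P_2$ inserted between the factors, each has one of the forms
$$(u^{\mathsf T}\bar Gv)(\bar u^{\mathsf T}G\bar v),\quad
(v^{\mathsf T}\bar u)(u^{\mathsf T}\bar GG\bar v),\quad
(u^{\mathsf T}\bar v)(\bar u^{\mathsf T}G\bar Gv),\quad
(v^{\mathsf T}\bar u)(u^{\mathsf T}\bar v)\operatorname{Tr}(G\bar G).$$
The first three are bounded by $\eta^{-2}\|v\|^2\|G\delta_y\|^2$. In the fourth, the trace is bounded by $\|G\|_{\rm HS}^2$, and each of the other two factors has $\ell^2$ norm in $y$ at most $\|v\|/\eta$. So the modulus of each of the sixteen terms, summed over $y\in\Lambda$, is at most $\eta^{-2}\|v\|^2\|G\|_{\rm HS}^2$. Since $\mathbb E\|G\|_{\rm HS}^2\le m_\Lambda/\eta$, we obtain
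$$\sum_{y\in B}\mathbb E|v^{\mathsf T}Z\delta_y|^2\le\|v\|^2\big(2sm_B/\eta+16q\varrho_+\big). \tag{5.5}$$

*Step 4: the mass of $G\delta_0$ in $B$.* Take expectations in (5.2) with $y=0$. By (5.3) and (5.4),
$$|\mathbb EG_{00}-A_{00}|\le2q\sqrt{m_\Lambda/m_-}\,\sqrt{\operatorname{Im}A_{00}\ \mathbb EW_0}\le\tfrac12\sqrt{\operatorname{Im}A_{00}\ \mathbb EW_0}.$$
Hence $\operatorname{Im}A_{00}\le2\,\mathbb EW_0$. Now (5.2)–(5.5) give
$$\begin{aligned}
\eta\,\mathbb E\|P_BG\delta_0\|^2&\le3\eta\|v\|^2\big(1+2sm_B/\eta+17q(1+\varrho_+)\big)\\
&\le C\,\mathbb EW_0\ \frac{\eta/s+m_B+qm_\Lambda}{m_-}.
\end{aligned} \tag{5.6}$$

*Step 5: relative concentration of $W_0$.* Since $\partial_{ab}G_{00}=-2\sqrt s\,G_{0a}G_{0b}$, the Poincaré inequality gives
$$\operatorname{Var}W_0\le s\,\mathbb E\|G\delta_0\|^4\le q\,\mathbb EW_0^2 .$$
So $\operatorname{Var}W_0\le2q(\mathbb EW_0)^2$, and
$$\mathbb P\big(W_0<\tfrac12\mathbb EW_0\big)\le8q. \tag{5.7}$$

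*Step 6: adding the absorption.* With $u=P_BG\delta_0$, the resolvent identity gives
$$\widetilde G_{00}-G_{00}=i\gamma\,u^{\mathsf T}(1-i\gamma G_B)^{-1}u .$$
As $\operatorname{Im}G_B\ge0$, the inverse has norm at most one. Thus $|\widetilde W_0-W_0|\le\gamma\|P_BG\delta_0\|^2$. The lemma follows from (5.7), (5.6) and Markov's inequality. ∎

## 6. Moving the absorption inwards

Assume the hypotheses of Theorem 1. Since $\alpha<d$, we can fix $\beta$ with
$$2\alpha-d<\beta<\frac{3\alpha-d}2 .$$
Note that $0<\beta<\alpha<d$. Fix $\delta\in(0,1)$ and $\kappa>0$ by
$$d\delta\le\min\{\beta+d-2\alpha,\ 2\alpha-2\beta\},\qquad\kappa=\frac{(d-\beta)\delta}2 .$$

**Proposition 6.1.** *Let $R$ be a sufficiently large integer, and let $r$ be an integer with $\frac12R^{1-\delta}\le r\le R^{1-\delta}$. Let $\Gamma\le\gamma_0$ be an absorption with $\Gamma\ge R^{-\beta}$ on $B_R$. Use tildes for the absorption $\Gamma+r^{-\beta}\mathbf 1_{B_r}$. Then, uniformly in $\Gamma$,*
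$$\mathbb P\Big(\big|\log\widetilde W_0-\log W_0\big|>\frac4{\log R}\Big)\le C(\log R)^{-c}.$$

*Proof.* Put $\eta=R^{-\beta}$, $\gamma=r^{-\beta}$, $\varepsilon=1/\log R$ and $\ell=\lfloor R/4\rfloor$. Let
$$\Lambda_1=B_\ell,\qquad\Lambda_2=(3\ell,0,\dots,0)+B_\ell,\qquad\Lambda=\Lambda_1\cup\Lambda_2\subset B_R,\qquad B=B_r\subset\Lambda_1 .$$
Call a pair $\{x,y\}$ with $x\in\Lambda_1$ and $y\in\Lambda_2$ a *bridge*. For large $R$, on every bridge $J(x-y)=0$ and $t(x-y)\asymp R^{-\alpha}$. Let $s\asymp R^{-2\alpha}$ be the minimum of $t(x-y)^2$ over all bridges.

**Part 1: Gaussian bridges.** Consider the modification in which $\xi_{xy}$ is standard Gaussian on every bridge. Write each bridge entry as the sum of independent centered Gaussians $X_{xy}$ and $X'_{xy}$, of variances $s$ and $t(x-y)^2-s$. Condition on everything except $X$. By (2.3), $G_\Lambda=(K+X)^{-1}$ with $\operatorname{Im}K\le-\eta$, so Lemma 5.1 applies conditionally.

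The quantities $m_F$ are now conditional expectations. By (2.4),
$$\mathbb Em_B\le CR^{d(1-\delta)},\qquad\mathbb Em_\Lambda\le CR^d .$$

To bound $m_-$ from below, take $L=\lfloor(\log R)^{1/(2d)}\rfloor$. Each $\Lambda_k$ contains at least $c(R/L)^d$ disjoint cubes of radius $L$, all intact. Apply Proposition 3.3 with all weights equal to $\eta$ and with $j=\eta R^{d-\kappa}\ge1$. This gives
$$\mathbb P\Big(\sum_{y\in\Lambda_k}W_y\le R^{d-\kappa}\Big)\le CL^{-c}+Ce^{CL^d}L^dR^{-\kappa}\le C(\log R)^{-c}.$$
If $m_{\Lambda_k}<\frac12R^{d-\kappa}$, the event on the left has conditional probability at least $1/2$. Hence
$$\mathbb P\big(m_-<\tfrac12R^{d-\kappa}\big)\le C(\log R)^{-c}.$$

On the complementary event, the expectation of the bound in Lemma 5.1 is at most
$$\frac C\varepsilon R^{\beta\delta+\kappa}\big(R^{2\alpha-d-\beta}+R^{-d\delta}+R^{2\beta-2\alpha}\big)\le\frac C\varepsilon R^{-\kappa}.$$
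Therefore, with Gaussian bridges,
$$\mathbb P\big(|\log\widetilde W_0-\log W_0|>2\varepsilon\big)\le C(\log R)^{-c}. \tag{6.1}$$

**Part 2: general bridges.** We use Lindeberg replacement (see [6]). Choose a smooth $\chi:\mathbb R\to[0,1]$ that vanishes on $[-2\varepsilon,2\varepsilon]$, equals one outside $(-4\varepsilon,4\varepsilon)$, and satisfies $|\chi^{(j)}|\le C\varepsilon^{-j}$ for $j\le3$. Put
$$\Phi=\chi(\log\widetilde W_0-\log W_0).$$
By (6.1), it suffices to show that $\mathbb E\Phi$ changes by $O(R^{-c})$ when the bridges are made Gaussian.

*A control quantity.* For a bridge $e=\{x,y\}$, define
$$a_x=\sqrt{\eta/W_0}\,|G_{0x}|,\qquad p_x=\eta|G_{xx}|,\qquad p_e=\eta|G_{xy}|,$$
and similarly $a_y,p_y$. In each definition, take the maximum of the values for $G$ and for $\widetilde G$. By (2.2), all these numbers are at most one. Put
$$\sigma_x=a_x+p_x+p_e,\qquad\sigma_y=a_y+p_y+p_e,\qquad M_e=a_x\sigma_y+a_y\sigma_x\le6 .$$
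Again by (2.2), $\sum_{x\in\Lambda}a_x^2\le2$ and $p_y^2+p_e^2\le\eta(W_y+\widetilde W_y)$. Using (2.4), we get
$$\mathbb E\sum_eM_e^2\le C\Big(1+\eta\sum_{y\in\Lambda}\mathbb E(W_y+\widetilde W_y)\Big)\le CR^{d-\beta}. \tag{6.2}$$
This holds for any law of the bridge entries that is independent of $V$.

*Derivatives.* Write $H_{xy}=H_{yx}=\eta\lambda$. Put $\Delta=\delta_x\delta_y^{\mathsf T}+\delta_y\delta_x^{\mathsf T}$ and $u=G\delta_0$. Then
$$\partial_\lambda^jG_{00}=(-\eta)^jj!\;u^{\mathsf T}\Delta(G\Delta)^{j-1}u .$$
Writing this out for $j=1,2,3$ gives
$$\begin{aligned}
|\partial_\lambda G_{00}|/W_0&\le2a_xa_y\le CM_e,\\
|\partial_\lambda^2G_{00}|/W_0&\le2(a_x^2p_y+a_y^2p_x+2a_xa_yp_e)\le CM_e,\\
|\partial_\lambda^3G_{00}|/W_0&\le12(p_xa_y+p_ea_x)(p_ya_x+p_ea_y)\le CM_e^2 .
\end{aligned}$$
The same bounds hold for $\widetilde G$. In the chain rule for $\partial_\lambda^3\Phi$, every term contains either a third derivative or at least two lower ones. Hence
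$$|\partial_\lambda^3\Phi|\le C\varepsilon^{-3}M_e^2. \tag{6.3}$$

*Stability.* We claim that changing $\lambda$ by at most $1/4$ changes $M_e$ by at most a constant factor. Denote the new values by primes. The resolvent identity gives, for every site $z$,
$$|G'_{xz}|\le|G_{xz}|+\tfrac14\big(p_x|G'_{yz}|+|G'_{xz}|\big),$$
and the same with $x$ and $y$ interchanged. Solving these two inequalities yields
$$|G'_{xz}|\le2\big(|G_{xz}|+p_x|G_{yz}|\big).$$
Also $|\partial_\lambda\log W_0|\le2$. The same facts hold for $\widetilde G$. Taking $z=0,x,y$ gives
$$a_x'\le C(a_x+p_xa_y),\qquad p_x'\le Cp_x,\qquad p_e'\le C(p_e+p_xp_y).$$
Thus $\sigma_x'\le C\sigma_x$ and, by symmetry, $\sigma_y'\le C\sigma_y$. It follows that $a_x'\sigma_y'\le C(a_x\sigma_y+a_yp_x)\le CM_e$, and likewise for $a_y'\sigma_x'$. This proves the claim.

*Interpolation.* For $\vartheta\in[0,1]$, let $H^\vartheta$ be the model in which each bridge is independently made Gaussian with probability $\vartheta$. Then $\frac d{d\vartheta}\mathbb E\Phi(H^\vartheta)$ is a sum over bridges $e$. Its $e$-th term is the difference between the values of $\mathbb E\Phi$ obtained by placing on $e$ a fresh standard Gaussian and a fresh copy of $\xi$.

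Expand both to second order in $\lambda$ about $\lambda=0$. The Taylor polynomials have the same expectation, because the first two moments agree.

We have $t(x-y)/\eta\le CR^{\beta-\alpha}$ with $\beta<\alpha$, and all moments are finite. So the fresh value of $\lambda$ and its value in $H^\vartheta$ both lie in $[-1/8,1/8]$, except on an event whose probability decays faster than every power of $R$. That event contributes negligibly, by (6.3), the bound $M_e\le6$, and Cauchy–Schwarz. Off that event, stability bounds $M_e$ on the whole Taylor interval by $CM_e(H^\vartheta)$, which is independent of the fresh variable. By (6.2) and (6.3),
$$\Big|\frac d{d\vartheta}\mathbb E\Phi(H^\vartheta)\Big|\le C\varepsilon^{-3}R^{3(\beta-\alpha)}R^{d-\beta}=C(\log R)^3R^{2\beta+d-3\alpha}.$$
The exponent is negative by the choice of $\beta$. Integrating over $\vartheta$ completes the proof. ∎

## 7. Proof of Theorem 1

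Define $R_{k+1}=\lceil R_k^{1/(1-\delta)}\rceil$, so that $\log R_k$ grows geometrically. Take the integer $R_1$ so large that $B_{R_1}$ contains the support of $J$, Proposition 6.1 applies for all $R\ge R_1$, and
$$\sum_kR_k^{-\beta}\le\gamma_0/2,\qquad\sum_k\frac4{\log R_k}\le1 .$$
For $0<\eta\le\gamma_0/2$, put
$$\Gamma_k=\eta+\sum_{j\ge k}R_j^{-\beta}\mathbf 1_{B_{R_j}} .$$
Let $G^{[k]}$ be the corresponding resolvent, and let $W^{[k]}=\operatorname{Im}G^{[k]}_{00}$. As $k\to\infty$, $\Gamma_k\to\eta$ uniformly. Hence $W^{[k]}$ converges to
$$W(E+i\eta):=\operatorname{Im}\langle\delta_0,(H-E-i\eta)^{-1}\delta_0\rangle .$$

**Comparison with a fixed absorption.** For each $j\ge k$, apply Proposition 6.1 with $R=R_{j+1}$, $r=R_j$ and $\Gamma=\Gamma_{j+1}$. Summing the errors gives
$$\mathbb P\big(W(E+i\eta)<e^{-1}W^{[k]}\big)\le\epsilon_k:=C\sum_{j>k}(\log R_j)^{-c}. \tag{7.1}$$
The numbers $\epsilon_k$ do not depend on $\eta$ and tend to zero.

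**A lower bound for fixed $k$.** By (2.2), $W^{[k]}\ge R_k^{-\beta}|G_{00}^{[k]}|^2$. By (2.3),
$$1/G_{00}^{[k]}=V_0-E-i\Gamma_k(0)-h^{\mathsf T}G'h,$$
where $h=(H_{x0})_{x\neq0}$ and $G'=(H^{(0)}-E-i\Gamma_k)^{-1}$. Split $h=h_1+h_2$ into its parts inside and outside $B_{R_k}$. By (2.2),
$$|h^{\mathsf T}G'h|\le\Big(R_k^{\beta/2}\|h_1\|+|h_2^{\mathsf T}G'h_2|^{1/2}\Big)^2 .$$
Lemma 2.2 applies to $h_2$. So, for fixed $k$, the random variables $1/W^{[k]}$ are tight uniformly in $\eta$. Combining this with (7.1) and letting $k\to\infty$, we obtain for every $E\in\mathbb R$
$$\lim_{u\downarrow0}\ \sup_{0<\eta\le\gamma_0/2}\mathbb P\big(W(E+i\eta)<u\big)=0. \tag{7.2}$$

**The spectral measure.** We use three standard facts about the Borel transform $G_{00}(z)=\int(E'-z)^{-1}\mu_0(dE')$; see [17, Chapter 3].

1. It has finite boundary values at almost every $E$.
2. The density of the absolutely continuous part of $\mu_0$ is $\pi^{-1}W(E+i0)$.
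3. The singular part of $\mu_0$ is concentrated on the set where $W(E+i\eta)\to\infty$.

By (7.2) and Fubini's theorem, almost surely $0<W(E+i0)<\infty$ for almost every $E$. So the density is positive almost everywhere.

We remove the singular part as in [2, 5]. The function $\Sigma_0(z)=V_0-1/G_{00}(z)$ does not depend on $V_0$. Let $\mathcal N$ be the set of $E$ at which $\Sigma_0(E+i\eta)$ fails to converge to a point of the open upper half-plane. We have just shown that $\mathcal N$ is almost surely Lebesgue null. By (2.4), $\mu_0(\mathcal N)=0$ almost surely.

Outside $\mathcal N$, the function $G_{00}=(V_0-\Sigma_0)^{-1}$ has a finite boundary value, so the singular part has no mass there either. Thus $\mu_0$ is almost surely equivalent to Lebesgue measure.

By translation invariance and countability, this holds for all $\mu_x$ simultaneously. The vectors $\delta_x$ span a dense subspace, so the spectrum of $H$ is $\mathbb R$ and is purely absolutely continuous. ∎
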